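\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\bH}{\mathbf H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cA}{\mathcal A}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\dat}{\mathfrak d}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Var}{Var}

\title[Mixing by local stirring]{Exponential mixing of passive scalars by locally stirred Navier-Stokes flows}
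\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the two-dimensional Navier-Stokes equations on the torus mix passive scalars exponentially fast, almost surely, when they are stirred by finitely many white-in-time forces supported in an {\it arbitrarily small} disc. The viscosity is arbitrary, and a bounded, time dependent deterministic force of any size may be added. The mixing rate is uniform in the diffusivity of the scalar and is at least a constant times the square of the noise amplitude. We also obtain Lagrangian chaos, enhanced dissipation and the cumulative form of Batchelor's law. The proof turns synchronization by {\it local} control into a gradient estimate, and combines it with Hardy's inequality.
\end{abstract}

\maketitle

\section{Introduction}\label{sec.intro}

A substance carried by an incompressible fluid is drawn into ever finer filaments, until it looks uniform at any fixed resolution. For a velocity field with bounded gradient, the scale of the filaments can decrease at most exponentially in time. Flows that achieve an exponential rate are believed to be typical, and this belief underlies Batchelor's theory of passive scalar turbulence \cite{Bat}. In practice a fluid is stirred by a device, such as a paddle or a jet, which occupies a small part of the container. Everywhere else the fluid moves according to the Navier-Stokes equations and receives no direct random input.

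Exponential mixing by Navier-Stokes flows was first proved by Bedrossian, Blumenthal and Punshon-Smith. They established Lagrangian chaos \cite{BBP1}, almost sure exponential mixing \cite{BBP2}, its uniformity in the diffusivity \cite{BBP3} and Batchelor's law \cite{BBP4}, for a white-in-time force that excites all high Fourier modes. Cooperman and Rowan \cite{CR} proved exponential mixing when only finitely many Fourier modes are excited. Lagrangian chaos under degenerate noise is also studied in \cite{NZZ} and, for the Boussinesq system, in \cite{CZ}. In these works the noise is built from Fourier modes, so it acts throughout the fluid. For noise that is localized in space, there are results on exponential convergence of the {\it law of the velocity} to equilibrium; see Shirikyan \cite{Sh} and the recent paper of Liu, Xiang and Zhang \cite{LXZ}. That property is also called mixing, but it does not imply that the flow mixes a scalar. To our knowledge, it has remained open whether a localized random force produces exponential mixing of scalars.

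We answer this question affirmatively. For weak noise, one step uses analyticity of the reference flow, an idea from data assimilation. Building on the nudging algorithm of Azouani, Olson and Titi \cite{AOT}, Biswas, Bradshaw and Jolly \cite{BBJ} showed that a finite rank nudging term built from a subdomain synchronizes a flow on the whole torus, up to any given tolerance, provided the reference flow is analytic with a large radius. Analyticity, in their case through a spectral inequality \cite{EV}, is what carries information from the subdomain to the rest of the fluid. We prove a synchronization statement of this kind for the linearized equations, with two fluid particles adjoined to the state. A random force can imitate the nudging term at a bounded cost. Absorbing a control into the noise is a known route to ergodicity \cite{HM,Sh,GMR}. Here it yields a gradient estimate, for which synchronization up to one fixed tolerance is enough.

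The second ingredient is a short passage from that gradient estimate to mixing. The approach of \cite{BBP2} goes through ergodicity of the velocity, Furstenberg's criterion and Harris' theorem. We allow a large deterministic force with arbitrary time dependence, so there need be no invariant measure to work with. Instead we integrate the gradient estimate over the positions of the two particles, use incompressibility, and close the resulting inequality with a Hardy-Poincar\'e inequality. Weighted energy estimates for the two-point motion have been used for prescribed random velocity fields, in the Kraichnan model \cite{CDG} and for random cellular flows \cite{NS}.

Section \ref{sec.main} contains the statements, and Section \ref{sec.prelim} collects the estimates and continuation results we need. Synchronization is proved in Section \ref{sec.nudge} and mixing in Section \ref{sec.mix}. We close with a summary in Section \ref{sec.summary}.

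\section{Statement of main results}\label{sec.main}

Let $\T^2=(\R/2\pi\mathbb Z)^2$. For scalars or vector fields of zero mean, put $\|\cdot\|_s=\|(-\Delta)^{s/2}\cdot\|_{L^2}$ and $\|\cdot\|=\|\cdot\|_0$. Let $\bH^s$ be the space of divergence free fields of zero mean with this norm. We write $\Pi$ for the orthogonal projector onto $\bH^0$, $A=-\Delta$ and $B(u,v)=\Pi(u\cdot\nabla v)$. We study
\begin{equation}\label{eq.nse}
du+\big(\nu Au+B(u,u)\big)\,dt=f\,dt+\ep\sum_{j=1}^N\Pi g_j\,dW_j,\qquad u(0)=u_0\in\bH^4 .
\end{equation}
Here $\nu>0$, the $W_j$ are independent Brownian motions, $f$ is deterministic, and the $g_j$ are smooth vector fields of zero mean. We allow $N=\infty$, and always assume
\begin{equation}\label{eq.standing}
f\in L^\infty(0,\infty;\bH^7),\qquad \sum_{j=1}^\infty\|g_j\|_7^2<\infty,\qquad 0<\ep\le1 .
\end{equation}

Fix an open disc $\Omega\subset\T^2$. We use one of two completeness conditions, in which $\psi$ ranges over all vector valued distributions on $\T^2$.
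\begin{itemize}
\item[(C1)] If $\langle\psi,g_j\rangle=0$ for all $j\ge1$, then $\curl\psi=0$ in $\Omega$.
\item[(C2)] If $\langle\psi,g_j\rangle=0$ for all $j\ge1$, then $\nabla\psi=0$ in $\Omega$.
\end{itemize}
Both can be met by forces that vanish outside $\Omega$. Let $\chi$ be smooth and nonzero exactly on $\Omega$, let $\{\phi_j\}$ be the real trigonometric basis of $L^2(\T^2)$, and let $b_j\neq0$ decay fast enough for \eqref{eq.standing}. The solenoidal forces
\begin{equation}\label{eq.example}
g_j=b_j\nabla^\perp(\chi\phi_j)
\end{equation}
satisfy (C1), because the hypothesis in (C1) says that all Fourier coefficients of $\chi\curl\psi$ vanish. For the same reason, the fields $b_j(\partial_i(\chi\phi_j),0)$ and $b_j(0,\partial_i(\chi\phi_j))$, $i=1,2$, together satisfy (C2).

A passive scalar of zero mean and diffusivity $\kappa\ge0$ solves
\begin{equation}\label{eq.scalar}
\partial_t\theta+u\cdot\nabla\theta=\kappa\Delta\theta,\qquad\theta(0)=\theta_0 .
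\end{equation}
We denote the Lagrangian flow of $u$ by $\Phi_t$.

\begin{thm}[Mixing by weak local stirring]\label{thm.1}
Assume {\rm(C1)} and let $f\in L^\infty(0,\infty;D(e^{\sigma A^{1/2}}))$ for some $\sigma>0$. There exist $N_*\in\mathbb N$ and $\ep_*,c>0$, depending only on $\nu$, $f$ and $(g_j)$, with the following property. Let $N_*\le N\le\infty$, $0<\ep\le\ep_*$, $u_0\in\bH^4$ and $\gamma=c\ep^2$.
\begin{enumerate}
\item For each $\kappa\ge0$ there is a random variable $D_\kappa$ such that, almost surely,
\begin{equation}\label{eq.mix}
\|\theta(t)\|_{-1}\le D_\kappa\,e^{-\gamma t}\|\theta_0\|_1
\end{equation}
for all $t\ge0$ and all $\theta_0\in H^1$ of zero mean. Moreover $\sup_\kappa\E D_\kappa^2<\infty$.
\item Almost surely, $\liminf_{t\to\infty}t^{-1}\log|\nabla\Phi_t(x)|\ge\gamma$ for almost every $x\in\T^2$.
\end{enumerate}
\end{thm}

{\bf Comments on Theorem \ref{thm.1}:}
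\begin{enumerate}
\item There is no restriction on the Grashof number, the radius of $\Omega$, or the analyticity radius $\sigma$. These affect only $N_*$, $\ep_*$ and $c$, which come from a compactness argument and are not explicit.
\item The noiseless flow may be a stable shear flow, or may have invariant vortices far from $\Omega$. The theorem says that arbitrarily weak noise in $\Omega$ destroys every such barrier to mixing.
\item We do not assume that $f$ is steady, periodic or stationary. Nothing is assumed or proved about ergodicity of $u$.
\end{enumerate}

As in \cite{BBP3,BBP4}, uniformity in $\kappa$ has two consequences. Let $P_{\le K}$ be the projector onto wave numbers $|k|\le K$.

\begin{cor}\label{cor.1}
In the setting of Theorem \ref{thm.1} the following hold.
\begin{enumerate}
\item For $0<\kappa\le1$ there are random variables $D'_\kappa$, with $\sup_\kappa\E D'_\kappa<\infty$, such that
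$\|\theta(t)\|\le D'_\kappa\,\kappa^{-1}e^{-\gamma t}\|\theta_0\|$ for all $t\ge 0$ and all $\theta_0\in L^2$ of zero mean.
\item Let $g\ne0$ be a smooth scalar of zero mean and $W_0$ a Brownian motion independent of $(W_j)_{j\geq1}$. Let $d\Theta+(u\cdot\nabla\Theta-\kappa\Delta\Theta)\,dt=g\,dW_0$ and $\Theta(0)=0$. There are $C$ and $K_0$, independent of $\kappa$, $K$ and $t$, such that
\[
C^{-1}\log K\le\E\|P_{\le K}\Theta(t)\|^2\le C\log K
\]
whenever $K\ge K_0$, $0\le\kappa\le K^{-2}$ and $t\ge\log K$.
\end{enumerate}
\end{cor}

When the noise is strong, the flow need not be close to an analytic one. Under the stronger condition (C2), a unique continuation theorem of Fabre and Lebeau \cite{FL,F} can take the place of analyticity.

\begin{thm}[Mixing by local stirring of any strength]\label{thm.2}
Assume {\rm(C2)} and \eqref{eq.standing}. Then the conclusions of Theorem \ref{thm.1} and Corollary \ref{cor.1} hold with $\ep_*=1$.
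\end{thm}

The sequence $(g_j)$ may be multiplied by any constant, so Theorem \ref{thm.2} covers noise of every amplitude. With $f=0$, it describes a fluid at an arbitrary Reynolds number that is forced only inside $\Omega$. It does not contain Theorem \ref{thm.1}, since solenoidal forces never satisfy (C2).

\section{Preliminaries}\label{sec.prelim}

Until the proof of Corollary \ref{cor.1}, constants do not depend on $\ep$, $N$, $\kappa$ or the time step $k$.

\subsection{Strong solutions on a unit interval}\label{sec.strong}
Let $\cY=\{Y\in C([0,1];\bH^6):Y(0)=0\}$. After a shift of time, equation \eqref{eq.nse} on $[k,k+1]$ reads
\begin{equation}\label{eq.path}
u(t)+\int_0^t\big(\nu Au+B(u,u)\big)\,ds=u_0+Y(t),\qquad 0\le t\le1,
\end{equation}
with
\[
Y=Y_k+Z,\qquad Y_k(t)=\int_0^tf(k+s)\,ds,\qquad Z(t)=\ep\sum_{j\le N}\Pi g_j\,W_j(t).
\]
Let $u^L(t)=Y(t)-\nu\int_0^tAe^{-\nu(t-s)A}Y(s)\,ds$, so that $\|u^L(t)\|_5\le C\|Y\|_\cY$. Then $v=u-u^L$ solves $v'+\nu Av+B(u,u)=0$. By the standard two-dimensional theory \cite[Chapter 2]{KS}, for $s=3,4$ the map $(u_0,Y)\mapsto u$ is continuously differentiable, and bounded on bounded sets, from $\bH^s\times\cY$ to $C([0,1];\bH^s)\cap L^2(0,1;\bH^{s+1})$. Put
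\[
\Gamma=\int_0^1\|\nabla u\|_{L^\infty}\,dt,\qquad U=1+\sup_{0\le t\le1}\|u(t)\|_4,\qquad J=e^{5\Gamma}U^5 .
\]
Following \cite{BBP2}, we use a Lyapunov function of the form
\[
V(u)=(1+\|u\|_4)^{20}e^{a\|u\|_1^2},\qquad a=\frac{\nu}{16B_1},\qquad B_1=\sum_j\|g_j\|_1^2 .
\]

\begin{lem}\label{lem.moment}
There are $C_0\ge1$ and $q\in(0,1)$ such that, for $Y=Y_k+Z$ and $u_0\in\bH^4$,
\[
\E\big[J^4V(u(1))^2\big]\le C_0^2\,V(u_0)^{2q}.
\]
\end{lem}

\begin{proof}
Let $\lambda(t)=e^{-\nu(1-t)/2}$. Since $(B(u,u),Au)=0$, It\^o's formula gives
\[
d(\lambda\|u\|_1^2)\le\lambda\,(C-\nu\|u\|_2^2)\,dt+\lambda\,dM,\qquad d\langle M\rangle\le4B_1\|u\|_2^2\,dt,
\]
for a martingale $M$. The variable $\exp(4a\int_0^1\lambda\,dM-8a^2\int_0^1\lambda^2d\langle M\rangle)$ has mean at most one, and $32a^2B_1=2a\nu$. Hence
\begin{equation}\label{eq.exp}
\E\exp\Big(4a\|u(1)\|_1^2+2a\nu e^{-\nu/2}\int_0^1\|u\|_2^2\,dt\Big)\le C\exp\big(4ae^{-\nu/2}\|u_0\|_1^2\big).
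\end{equation}
Let $\Lambda=1+\|Y\|_\cY+\sup_t\|u(t)\|_1$. The same formula and the Burkholder-Davis-Gundy inequality give $\E\Lambda^m\le C_m(1+\|u_0\|_1)^m$ for every $m$.

The remaining estimates are pathwise. We have $\|u\|_{L^\infty}\le C\|u\|_1^{7/8}\|u\|_5^{1/8}$ and $\|u\|_4\le\|u\|_1^{1/4}\|u\|_5^{3/4}$. Therefore
\[
\frac12\frac d{dt}\|v\|_4^2+\nu\|v\|_5^2\le C\|u\|_{L^\infty}\|u\|_4\|v\|_5\le C\Lambda^{9/8}(\|v\|_5+\Lambda)^{15/8}\le\frac\nu2\|v\|_5^2+C\Lambda^{18}.
\]
Since also $\|v\|_5^2\ge C^{-1}\Lambda^{-2/3}\|v\|_4^{8/3}$, comparison with the corresponding ODE yields
\begin{equation}\label{eq.smooth}
\|u(t)\|_4\le C\Lambda^9\min\{1+\|u_0\|_4,\;t^{-3/2}\}.
\end{equation}
The Brezis-Gallouet inequality \cite{BG} gives $\|\nabla u\|_{L^\infty}\le C(1+\|u\|_2)\log^{1/2}(e+\|u\|_4)$. By Young's inequality and the second bound in \eqref{eq.smooth},
\[
20\,\Gamma\le a\nu e^{-\nu/2}\int_0^1\|u\|_2^2\,dt+C(1+\log\Lambda).
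\]
Using the first bound in \eqref{eq.smooth} for $U$ and the second for $u(1)$, we obtain
\[
J^4V(u(1))^2\le C(1+\|u_0\|_4)^{20}\Lambda^{C}\exp\Big(2a\|u(1)\|_1^2+a\nu e^{-\nu/2}\int_0^1\|u\|_2^2\,dt\Big).
\]
The Cauchy-Schwarz inequality and \eqref{eq.exp} give the lemma with $q=\max\{1/2,e^{-\nu/4}\}$.
\end{proof}

\subsection{Gevrey regularity}
Let $\cY_f$ be the closure of $\{Y_k:k\ge0\}$ in $\cY$. It is compact by \eqref{eq.standing} and the Arzel\`a-Ascoli theorem. Suppose $f$ is as in Theorem \ref{thm.1}. By weak-star compactness, every $Y\in\cY_f$ is the primitive of a force in $L^\infty(0,1;D(e^{\sigma A^{1/2}}))$. The Gevrey estimate of Foias and Temam \cite{FT} then shows that the solution of \eqref{eq.path} is bounded in $D(e^{\sigma'A^{1/2}})$ on $[1/2,1]$, for some $\sigma'>0$. Thus there is $C_u\geq 1$ such that, for all spatial multi-indices $\beta$,
\begin{equation}\label{eq.analytic}
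|\partial^\beta u|\le C_u^{|\beta|+1}|\beta|!\qquad\text{on }\T^2\times[1/2,1].
\end{equation}

\subsection{From the subdomain to the whole torus}
The fields to which we apply the local-to-global principle have point singularities, so we need a local version of it. For flows that are not analytic we use the following result of \cite{F}, which extends \cite{FL}. We state it only for continuous coefficients.

\begin{thm}[\cite{F}]\label{thm.fabre}
Let $D\subset\R^2$ be a disc and $I$ a bounded open interval. Let the vector field $\mathbf a$ and the matrix field $\mathbf c$ be continuous on $\overline{D\times I}$. Suppose $\psi\in L^2(I;H^1(D))$ and $\pi\in L^2(D\times I)$ satisfy
\[
\partial_t\psi-\nu\Delta\psi+\mathbf a\cdot\nabla\psi+\mathbf c\,\psi+\nabla\pi=0,\qquad\nabla\cdot\psi=0 .
\]
If $\psi=0$ on $D'\times I$ for a nonempty open set $D'\subset D$, then $\psi=0$ on $D\times I$.
\end{thm}

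\begin{lem}\label{lem.continue}
Let $I=(1/2,1)$, let $u\in C(\bar I;\bH^4)$, and let $x_1,x_2:I\to\T^2$ be continuous. Put $\cO=\{(x,t):t\in I,\ x\neq x_1(t),x_2(t)\}$. Let $S\in L^\infty(I;H^{-3})$ be a vector valued distribution vanishing on $\cO$, and let $\psi\in L^\infty_{\rm loc}(I;\bH^{-1/2})$ solve
\begin{equation}\label{eq.adjoint}
-\partial_t\psi+\nu A\psi=\Pi(G+S),\qquad G=(\nabla\psi+\nabla\psi^T)u .
\end{equation}
Assume one of the following:
\begin{itemize}
\item[(a)] $u$ satisfies \eqref{eq.analytic}, and $\curl\psi=0$ in $\Omega\times I$;
\item[(b)] $\nabla\psi=0$ in $\Omega\times I$.
\end{itemize}
Then $\curl\psi=0$ in $\cO$.
\end{lem}

\begin{proof}
Suppose $\psi$ is locally $L^\infty_tH^s_x$ in $\cO$, with $-1/2\le s\le4$. The operator $\Pi$ has order zero and its kernel is smooth off the diagonal. So the right side of \eqref{eq.adjoint} is locally $L^\infty_tH^{s-1}_x$ in $\cO$. A cutoff and Duhamel's formula show that $\psi$ is locally $L^\infty_tH^{s+1/2}_x$. Hence $\psi$ and the associated pressure are locally $L^\infty_tH^4_x$ in $\cO$. In case (a) the iteration continues for all $s$.

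{\it Case} (a). We show that $\zeta=\curl\psi$ is analytic in $x$, by weighted estimates of a classical kind (compare \cite{Kah}). Let $Q$ be a space-time ball of radius at most one with closure in $\cO$, and let $\rho$ be the distance to its complement. Put
\[
a_n=\max_{|\beta|=n}\|\rho^n\partial^\beta\psi\|_{L^2(Q)},\qquad z_n=\max_{|\beta|=n}\|\rho^{n+1}\partial^\beta\zeta\|_{L^2(Q)} .
\]
Apply the identity $\|\nabla v\|^2=\|\curl v\|^2+\|\nabla\cdot v\|^2$ to $v=\rho^{n+1}\partial^\beta\psi$. This gives
\[
a_{n+1}\le z_n+C(n+1)a_n .
\]
In $Q$ we have $-\partial_t\zeta-\nu\Delta\zeta=\curl G$. Apply $\partial^\beta$, multiply by $\rho^{2n+4}\partial^\beta\zeta$ and integrate by parts. With \eqref{eq.analytic} and the Leibniz rule, we get
\begin{align*}
z_{n+1}&\le C(n+2)z_n+C\max_{|\beta|=n}\|\rho^{n+2}\partial^\beta G\|_{L^2(Q)}\\
&\le C(n+2)z_n+C\sum_{i=0}^n\frac{n!}{i!}\,C_u^{n-i+1}a_{i+1}.
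\end{align*}
Thus $m_n=(a_n+z_{n-1})/n!$ satisfies $m_{n+2}\le C\sum_{i=0}^nC_u^{n-i+1}m_{i+1}$. By induction, $m_n$ grows at most geometrically. For some $L$ it follows that
\[
\sum_\beta\big(L^{|\beta|}|\beta|!\big)^{-2}\|\rho^{|\beta|+1}\partial^\beta\zeta\|_{L^2(Q)}^2<\infty .
\]
Cover $\cO$ by countably many such balls and use Fubini's theorem. For almost every $t$, the function $\zeta(\cdot,t)$ is analytic on the connected set $\T^2\setminus\{x_1(t),x_2(t)\}$. It vanishes on an open subset, hence on all of it.

{\it Case} (b). On $\Omega$ we have $\psi=\psi_\Omega(t)$, and $\psi_\Omega$ is locally Lipschitz by \eqref{eq.adjoint}. Let $\tilde\psi=\psi-\psi_\Omega$. Then
\[
G=u\cdot\nabla\tilde\psi-(\nabla u)^T\tilde\psi+\nabla(u\cdot\tilde\psi).
\]
On a disc, a vector depending only on $t$ is a gradient. So, after time is reversed, $\tilde\psi$ satisfies the system of Theorem \ref{thm.fabre} in every small cylinder with closure in $\cO$. Given $(x,t)\in\cO$, join $\Omega$ to $x$ by a finite chain of overlapping discs whose closures avoid $x_1$ and $x_2$ at all times near $t$. Applying Theorem \ref{thm.fabre} along the chain gives $\tilde\psi=0$ near $(x,t)$.
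\end{proof}

\subsection{A Hardy-Poincar\'e inequality}
We use two spaces of points $p=(x,r)$, each with Lebesgue measure:
\[
\cM_1=\T^2\times(\T^2\setminus\{0\}),\qquad\cM_0=\T^2\times(\R^2\setminus\{0\}).
\]
A point of $\cM_1$ stands for two particles at $x$ and $x+r$, and $|r|$ is their distance on the torus. A point of $\cM_0$ stands for a particle and a tangent vector.

\begin{lem}\label{lem.hardy}
Let $F$ be a bounded, square integrable $C^1$ function on $\cM\in\{\cM_0,\cM_1\}$. If $\cM=\cM_1$, assume $\int F\,dp=0$. Then, for an absolute constant $C_P$,
\[
\int_\cM F^2\,dp\le C_P\int_\cM\big(|\nabla_xF|^2+|r|^2|\nabla_rF|^2\big)\,dp .
\]
\end{lem}

\begin{proof}
On $\cM_0$, integrate $\nabla_r\cdot(rF^2)=2F^2+2F\,r\cdot\nabla_rF$ over $\{R_1<|r|<R_2\}$. The boundary terms vanish as $R_1\to0$ and along a sequence $R_2\to\infty$. This gives Hardy's inequality $\int F^2\le\int|r|^2|\nabla_rF|^2$.

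On $\cM_1$, let $m$ be the mean of $F$ over $E=\{|r|>1/2\}$. Let $\vartheta(r)$ be a cutoff equal to $1$ for $|r|\le1/2$ and to $0$ for $|r|\ge1$. Hardy's inequality for $\vartheta\,(F-m)$ gives
\[
\int F^2\le\int(F-m)^2\le2\int|r|^2|\nabla_rF|^2+C\int_E(F-m)^2 .
\]
We conclude with the usual Poincar\'e inequality on the smooth connected domain $E$.
\end{proof}

\section{Synchronization by local nudging}\label{sec.nudge}

Let $\mathcal B=\{b\in C([0,1];\R^2):b(0)=0\}$. Given a solution $u$ of \eqref{eq.path} and $b\in\mathcal B$, we move particles by
\begin{equation}\label{eq.particle}
x(t)=x_0+\int_0^tu(x(s),s)\,ds+b(t).
\end{equation}
The path $b$ will represent molecular diffusion, and it is the same for both particles. Thus $r'=u(x+r)-u(x)$ on $\cM_1$, while $r'=\nabla u(x)r$ on $\cM_0$. In both cases the map $p(0)\mapsto p(1)$ is a bijection preserving Lebesgue measure, and
\begin{equation}\label{eq.sep}
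|r(1)|\ge e^{-\Gamma}|r(0)| .
\end{equation}

We place both cases in one compact family. For $\ell\ge0$ put
\[
D_\ell v(x,e)=\int_0^1(e\cdot\nabla)v(x+s\ell e)\,ds,
\]
which equals $\ell^{-1}(v(x+\ell e)-v(x))$ when $\ell>0$. On $\cM_1$, lift $r(0)$ to $[-\pi,\pi]^2$ and set $\ell=|r(0)|$. On $\cM_0$, set $\ell=0$. In both cases $r(t)=|r(0)|\,e(t)$, where
\begin{equation}\label{eq.e}
e'=D_\ell u(x,e),\qquad e(0)=e_0,\qquad|e_0|=1 .
\end{equation}
The triple $(x_0,\ell,e_0)$ lies in the compact set
\[
\mathcal Q=\{(x_0,\ell,e_0)\in\T^2\times[0,\infty)\times S^1:\ell e_0\in[-\pi,\pi]^2\}.
\]
A {\it datum} is a point $\dat=(u_0,Y,b,x_0,\ell,e_0)$ of $\mathcal D=\bH^3\times\cY\times\mathcal B\times\mathcal Q$, which we equip with the sum of the metrics.

We linearize \eqref{eq.path}, \eqref{eq.particle} and \eqref{eq.e} with $\ell$ fixed, and add a nudging term with amplitudes $h\in L^2(0,1;\R^m)$:
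\begin{equation}\label{eq.lin}
\begin{split}
w'+\nu Aw+B(u,w)+B(w,u)&=\sum_{j\le m}h_j\,\Pi g_j,\\
\xi'&=\nabla u(x)\xi+w(x),\\
\eta'&=\nabla u(x+\ell e)\eta+(D_\ell\nabla u)(x,e)\,\xi+D_\ell w(x,e).
\end{split}
\end{equation}
The perturbation of $r$ is $|r(0)|\eta$. Let $X=\bH^3\times\R^2\times\R^2$. If $\tau\in X$ is the initial value of $(w,\xi,\eta)$, we write the value at time one as
\[
\cJ_\dat\tau+\cA_\dat h .
\]

\begin{lem}\label{lem.J}
The operator $\cJ_\dat$ is compact on $X$. For fixed $m$, both $\cJ_\dat$ and $\cA_\dat$ depend continuously on $\dat\in\mathcal D$ in operator norm. There is $C_*\ge1$ such that $e^\Gamma\|\cJ_\dat\|\le C_*J$ whenever $u_0\in\bH^4$.
\end{lem}

\begin{proof}
Let $h=0$ and $\|\tau\|_X\le1$. The energy estimate gives $\|w(t)\|\le e^\Gamma$. Next,
\[
\frac12\frac d{dt}\|w\|_3^2+\nu\|w\|_4^2\le C\|u\|_3\|w\|^{1/4}\|w\|_4^{7/4}\le\nu\|w\|_4^2+C\|u\|_3^8\|w\|^2 .
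\]
So $B(u,w)+B(w,u)$ is bounded in $C([0,1];\bH^2)$. By Duhamel's formula $w(1)$ is bounded in $\bH^{7/2}$, which proves compactness. If $u_0\in\bH^4$, we also get $\|w(t)\|_3\le Ce^\Gamma U^4$. Since $|e(t)|\le e^\Gamma$, Gronwall's inequality gives $|\xi|\le Ce^{2\Gamma}U^4$ and then $|\eta|\le Ce^{4\Gamma}U^5$. This is the stated bound.

For continuity, note that $u$ depends continuously on $\dat$ in $C([0,1];\bH^3)\cap L^2(0,1;C^2)$. Hence so do the paths $x$ and $e$, uniformly in $t$, and the solution operator of the first equation of \eqref{eq.lin}, in norm. The coefficients of the last two equations are continuous in $L^2(0,1)$. Finally, the functionals $w\mapsto w(x)$ and $w\mapsto D_\ell w(x,e)$ on $\bH^3\subset C^{1,1/2}$ are norm continuous in $(x,\ell,e)$, including at $\ell=0$.
\end{proof}

The next result is our counterpart of the approximate synchronization theorem of \cite{BBJ}. Finitely many local forces reduce any infinitesimal error, in the flow and in the particles, by any prescribed factor.

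\begin{prop}\label{prop.sync}
Let $\dat$ be a datum with $u_0\in\bH^4$ and $b=0$. Assume either {\rm(C1)} and \eqref{eq.analytic}, or {\rm(C2)}. For every $\delta>0$ there are $m\in\mathbb N$ and a bounded finite rank operator $K:X\to L^2(0,1;\R^m)$ such that
\[
\|\cJ_\dat-\cA_\dat K\|<\delta .
\]
\end{prop}

\begin{proof}
The compact operator $\cJ_\dat$ is a norm limit of operators of finite rank. It is therefore enough to show that the vectors $\cA_\dat h$, with $m$ and $h$ arbitrary, are dense in $X$. Let $(\psi_1,\alpha_1,\beta_1)\in\bH^{-3}\times\R^2\times\R^2$ annihilate them. We show that it is zero.

{\it The adjoint system.} Let $(\alpha,\beta)(t)$ solve the adjoint of the homogeneous linear system for $(\xi,\eta)$ obtained by setting $w=0$, with value $(\alpha_1,\beta_1)$ at $t=1$. Define a distribution $S(t)$ by
\[
\langle S(t),v\rangle=\alpha(t)\cdot v(x(t))+\beta(t)\cdot D_\ell v(x(t),e(t)).
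\]
It is supported at the points $x_1=x$ and $x_2=x+\ell e$, which are $C^1$ functions of $t$. They are distinct at all times if $\ell>0$, and coincide if $\ell=0$. Solutions of \eqref{eq.lin} satisfy $(\alpha\cdot\xi+\beta\cdot\eta)'=\langle S,w\rangle$.

Let $\mathcal U(s,t)$ be the evolution operator of the first equation in \eqref{eq.lin}, and put
\[
\psi(t)=\mathcal U(1,t)^*\psi_1+\int_t^1\mathcal U(s,t)^*\Pi S(s)\,ds .
\]
This function is weakly continuous in $\bH^{-3}$ and solves \eqref{eq.adjoint}. As $u\in C([0,1];\bH^4)$, Duhamel's formula gives the usual smoothing bound
\[
\|\mathcal U(s,t)v\|_{s_2}\le C(s-t)^{-(s_2-s_1)/2}\|v\|_{s_1},\qquad0\le s_1\le s_2\le3 .
\]
Take $s_1=1/2$, with $s_2=3$ for the first term of $\psi$ and $s_2=9/4$ for the second. Since $H^{9/4}\subset C^1$, we find that $\psi\in L^\infty_{\rm loc}([0,1);\bH^{-1/2})$.

The pairing of $(\psi_1,\alpha_1,\beta_1)$ with $\cA_\dat h$ equals $\sum_j\int_0^1h_j(t)\langle\psi(t),g_j\rangle\,dt$. Hence $\langle\psi(t),g_j\rangle=0$ for all $j$ and $t$. By (C1) or (C2), Lemma \ref{lem.continue} applies. Thus, for $1/2<t<1$, the distribution $\zeta(t)=\curl\psi(t)$ is supported at the points $x_i(t)$.

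{\it Removing the point vortices.} Since $\zeta(t)\in H^{-3/2}$, it contains no derivatives of Dirac masses. So
\[
\zeta(t)=\sum_ic_i(t)\,\delta_{x_i(t)},
\]
with one term if $\ell=0$ and two if $\ell>0$. Testing \eqref{eq.adjoint} with a fixed cutoff shows that each $c_i$ is locally Lipschitz. Therefore $\partial_t\zeta=\sum_i(c_i'\delta_{x_i}-c_i\,x_i'\cdot\nabla\delta_{x_i})$ belongs to $H^{-5/2}$ for almost every $t$. So does $\curl G$, because $\nabla\psi\in H^{-3/2}$. Taking the curl of \eqref{eq.adjoint}, we conclude that
\[
\nu\sum_ic_i\,\Delta\delta_{x_i}+\curl S\in H^{-5/2}\qquad\text{for a.e. }t\in(1/2,1).
\]
A distribution of finite support in $H^{-5/2}$ has no terms of second order. If $\ell>0$, then $\curl S$ has order one, so $c_1=c_2=0$. If $\ell=0$, the vanishing of the second order terms means that
\[
\nu c_1|k|^2\pm(\beta\cdot k^\perp)(e\cdot k)=0\qquad\text{for all }k\in\R^2 .
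\]
Taking $k$ perpendicular to $e$ gives $c_1=0$ again.

Thus $\zeta=0$, and so $\psi=0$, on $(1/2,1)$. Weak continuity gives $\psi_1=0$, and \eqref{eq.adjoint} gives $\curl S=0$ on $(1/2,1)$. If $\ell>0$, then $S=(\alpha-\beta/\ell)\delta_{x_1}+(\beta/\ell)\delta_{x_2}$, so $\alpha=\beta=0$. If $\ell=0$, then $\alpha\cdot k^\perp$ and $(\beta\cdot k^\perp)(e\cdot k)$ vanish for all $k$. As $e\ne0$, again $\alpha=\beta=0$. Letting $t\to1$ gives $\alpha_1=\beta_1=0$.
\end{proof}

\section{Mixing by local stirring}\label{sec.mix}

In this section we assume the hypotheses of either Theorem \ref{thm.1} or Theorem \ref{thm.2}. Let $\cM$ be $\cM_0$ or $\cM_1$. In \eqref{eq.particle}, let $b$ be $\sqrt{2\kappa}$ times a planar Brownian motion independent of the $W_j$. For $z=(u,p)\in\bH^4\times\cM$, let $z_1=(u_1,p_1)$ be the state after one unit of time, with $Y=Y_k+Z$. The transition operator from time $k$ to time $k+1$ is
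\[
T_kF(z)=\E F(z_1).
\]

At $z=(u,x,r)$ we write tangent vectors as $(w,\xi,|r|\eta)$, with $w\in\bH^4$, and give them the length $\|(w,\xi,\eta)\|_X$. Let $|\nabla F(z)|$ be the corresponding norm of the derivative of $F$. In particular,
\begin{equation}\label{eq.dom}
|\nabla F|^2\ge|\nabla_xF|^2+|r|^2|\nabla_rF|^2 .
\end{equation}
Let $\mathcal C$ be the class of bounded $C^1$ functions on $\bH^4\times\cM$ for which $|\nabla F|^2/V$ is bounded.

The following is a version of the gradient estimate of Hairer and Mattingly \cite{HM}. What matters for us is that the first term on the right is a variance, and that the constants are uniform as $r\to0$.

\begin{prop}\label{prop.grad}
There exist $N_*$, $\ep_*>0$, $\kappa_*>0$ and $C_1\ge1$ such that the following holds for $N\ge N_*$, $\ep\le\ep_*$, $\kappa\le\kappa_*$ and all $k$. The operator $T_k$ maps $\mathcal C$ to itself, and for $F\in\mathcal C$,
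\begin{equation}\label{eq.grad}
\frac{|\nabla T_kF|^2}{V}\le\frac{2C_1^2}{\ep^2}\big(T_k(F^2)-(T_kF)^2\big)+\frac12\,T_k\Big(\frac{|\nabla F|^2}{V}\Big).
\end{equation}
Under the hypotheses of Theorem \ref{thm.2} one can take $\ep_*=1$.
\end{prop}

\begin{proof}
Fix $z$ and a tangent vector $\tau$ of length one, and let $\dat$ be the associated random datum. The derivative of $z_1$ in the direction $\tau$ is $\cJ_\dat\tau$, where the last component is measured in units of $|r(0)|$. By \eqref{eq.sep}, a vector $y$ written in these units has length at most $e^\Gamma\|y\|_X$ at $z_1$.

By Lemma \ref{lem.J}, the derivative of $F(z_1)$ is bounded by a constant times $JV(u_1)^{1/2}$. By Lemma \ref{lem.moment}, this is bounded in $L^4(\Prob)$, locally uniformly in $u$. We may therefore differentiate under the expectation. It follows that $T_kF\in\mathcal C$ and
\[
D(T_kF)(z)\tau=\E\big[DF(z_1)\cJ_\dat\tau\big].
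\]
We will split $\cJ_\dat\tau=y+y'$ so that
\begin{equation}\label{eq.split}
\E\big[e^{2\Gamma}\|y\|_X^2V(u_1)\big]\le\frac{V(u)}4,\qquad
\big|\E[DF(z_1)y']\big|\le\frac{C_1}\ep\big(\Var F(z_1)\big)^{1/2}.
\end{equation}
Granting this, the Cauchy-Schwarz inequality gives
\[
|D(T_kF)(z)\tau|^2\le\frac{2C_1^2}{\ep^2}\Var F(z_1)+\frac{V(u)}2\,\E\frac{|\nabla F(z_1)|^2}{V(u_1)} .
\]
Since $V\ge1$, this implies \eqref{eq.grad}.

{\it Large velocities.} Choose $R$ so that $M:=C_*^2C_0R^q\le R/4$. If $V(u)>R$, take $y'=0$. Then \eqref{eq.split} follows from Lemmas \ref{lem.moment} and \ref{lem.J}. From now on, let $V(u)\le R$ and put $\delta=(16M)^{-1/2}$.

{\it Choice of the nudging operators.} In the setting of Theorem \ref{thm.1}, let $\cK_Z=\{0\}$. In the setting of Theorem \ref{thm.2}, let $\cK_Z\subset\cY$ be a compact set with $\Prob(Z\notin\cK_Z)\le\delta^4/2$ for all $N$ and all $\ep\le1$. Such a set exists because $Z$ is bounded in probability in $C^{1/4}([0,1];\bH^7)$. The set
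\[
\cK=\{V\le R\}\times(\cY_f+\cK_Z)\times\{0\}\times\mathcal Q
\]
is compact in $\mathcal D$, and Proposition \ref{prop.sync} applies at each of its points. By Lemma \ref{lem.J}, we can cover $\cK$ by finitely many open balls $O_i$, with operators $K_i$ such that
\[
\|\cJ_\dat-\cA_\dat K_i\|<\delta\qquad\text{for all }\dat\in O_i .
\]
Let $N_*$ be the largest of the corresponding integers $m$. Choose Lipschitz functions $\rho_i\ge0$ on $\mathcal D$, vanishing outside $O_i$, such that $\sum\rho_i\le1$ everywhere and $\sum\rho_i=1$ within some distance $\delta_1>0$ of $\cK$.

Let $E$ be the event that $\sum\rho_i(\dat)<1$. Choose $\kappa_*$ so that $\Prob(\sup|b|>\delta_1/2)\le\delta^4/2$ for $\kappa\le\kappa_*$. In the setting of Theorem \ref{thm.1}, also choose $\ep_*$ so that $\Prob(\|Z\|_\cY>\delta_1/2)\le\delta^4/2$ for $\ep\le\ep_*$ and all $N$. In both settings $\Prob(E)\le\delta^4$. Define
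\[
y'=\sum_i\rho_i(\dat)\,\cA_\dat K_i\tau,\qquad y=\cJ_\dat\tau-y' .
\]
Then $e^\Gamma\|y\|_X\le C_*J(\delta+\mathbf 1_E)$. By Lemma \ref{lem.moment},
\[
\E\big[e^{2\Gamma}\|y\|_X^2V(u_1)\big]\le2M\big(\delta^2+\Prob(E)^{1/2}\big)\le4M\delta^2=\frac14 .
\]
This proves the first inequality in \eqref{eq.split}.

{\it Absorbing the nudging term into the noise.} Fix $i$. The function $h=K_i\tau$ is deterministic. Put $H(t)=\sum_j\Pi g_j\int_0^th_j\,ds$. Regard $\rho=\rho_i(\dat)$ and $\Xi=F(z_1)-T_kF(z)$ as functions of $Y$, suppressing their dependence on $b$. The derivative of $\Xi$ in the direction $H$ is $DF(z_1)\cA_\dat h$. Since $N\ge N_*$, the Cameron-Martin formula gives
\[
\E\big[(\rho\,\Xi)(Y+sH)\big]=\E\big[(\rho\,\Xi)(Y)L_s\big],\qquad
L_s=\exp\Big(\frac s\ep\int_0^1h\cdot dW-\frac{s^2}{2\ep^2}\|h\|_{L^2}^2\Big).
\]
Equivalently,
\[
\E\Big[\rho(Y)\frac{\Xi(Y+sH)-\Xi(Y)}s\Big]
=\E\Big[(\rho\,\Xi)(Y)\frac{L_s-1}s\Big]-\E\Big[\frac{\rho(Y+sH)-\rho(Y)}s\,\Xi(Y+sH)\Big].
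\]
Let $s\to0$. On the left we use dominated convergence, as $\rho$ has bounded support. On the right, $\Xi$ is bounded and continuous, and $\rho$ is Lipschitz. We obtain
\[
\big|\E[\rho\,DF(z_1)\cA_\dat h]\big|\le\big(\ep^{-1}\|h\|_{L^2}+\operatorname{Lip}(\rho)\|H\|_\cY\big)\,(\E\,\Xi^2)^{1/2}.
\]
Summing over $i$ gives the second inequality in \eqref{eq.split}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm.1} and \ref{thm.2}]
First let $\kappa\le\kappa_*$. Put $\mu=\ep^2/(2C_1^2)$. Then \eqref{eq.grad} can be written as
\begin{equation}\label{eq.key}
(T_kF)^2+\mu\frac{|\nabla T_kF|^2}V\le T_k\Big(F^2+\frac\mu2\,\frac{|\nabla F|^2}V\Big).
\end{equation}
For $u\in\bH^4$ define
\[
\cE[F](u)=\int_\cM\Big(F^2+\mu\frac{|\nabla F|^2}V\Big)(u,p)\,dp .
\]
Call $F\in\mathcal C$ {\it admissible} if $\cE[F]/V$ is bounded and, when $\cM=\cM_1$, also $\int F(u,p)\,dp=0$ for every $u$. For such $F$, Lemma \ref{lem.hardy} and \eqref{eq.dom} give
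\[
\cE[F](u)\le(C_P+1)\int_\cM|\nabla F(u,p)|^2\,dp .
\]
Now integrate \eqref{eq.key} in $p$. The velocity $u_1$ does not depend on $p$, and $p\mapsto p_1$ preserves Lebesgue measure. Hence
\begin{equation}\label{eq.contract}
\cE[T_kF](u)\le\E\Big[\Big(1-\frac\lambda{V(u_1)}\Big)\cE[F](u_1)\Big],\qquad\lambda=\frac\mu{2(C_P+1)} .
\end{equation}
For the same reason, $T_k$ preserves the zero mean condition.

To iterate \eqref{eq.contract}, put $\lambda'=\lambda/(8M^2)$ and $\widetilde V=1+\lambda'V$. Lemma \ref{lem.moment} and the choice of $R$ give $\E V(u_1)\le m:=V(u)/4+M$. By Jensen's inequality,
\[
\E\Big[\Big(1-\frac\lambda{V(u_1)}\Big)\widetilde V(u_1)\Big]\le1-\frac\lambda m+\lambda'm .
\]
If $V(u)\ge4M$, the right side is at most $1+\lambda'V(u)/2$. Otherwise $m\le2M$, and it is at most $1-\lambda/(4M)$. In both cases it is at most $(1-\lambda'/4)\widetilde V(u)$. Thus $\cE[F]\le L\widetilde V$ implies $\cE[T_kF]\le(1-\lambda'/4)L\widetilde V$, and $T_kF$ is admissible.

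Write $\lambda'/4=c_1\ep^2$. Let $F=F(p)$ be admissible, and let $F_n=T_0\cdots T_{n-1}F$. By the Markov property, $F_n(u_0,p)=\E F(p(n))$. We have shown that
\begin{equation}\label{eq.decay}
\int_\cM F_n(u_0,p)^2\,dp\le2V(u_0)\,e^{-c_1\ep^2n}\int_\cM\big(F^2+|\nabla F|^2\big)\,dp .
\end{equation}
We set $c=\min\{c_1/16,\kappa_*\}$ and $\gamma=c\ep^2$.

Let $\Gamma_n=\int_n^{n+1}\|\nabla u\|_{L^\infty}\,dt$. Since $q<1$, iterating Lemma \ref{lem.moment} gives
\begin{equation}\label{eq.uniform}
\sup_n\E\big[V(u(n))^2+e^{4\Gamma_n}\big]\le CV(u_0)^2 .
\end{equation}

{\it Proof of} (1). We pass from two-point decay to almost sure mixing as in \cite{DKK,BBP2}. Let $S_{s,t}$ be the solution operator of \eqref{eq.scalar} on functions of zero mean, and let $\Phi^\kappa_t$ be the flow of \eqref{eq.particle}. For a test function $\phi$, the number $(\theta(n),\phi)$ is the average over $b$ of $\int\theta_0(x)\,\phi(\Phi_n^\kappa(x))\,dx$.

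Let $\phi$ be an element of the real trigonometric basis with wave number $k\ne0$. The function $F(x,r)=\phi(x)\phi(x+r)$ is admissible on $\cM_1$. By Jensen's inequality and \eqref{eq.decay},
\[
\E\,(\theta(n),\phi)^2\le\int_{\cM_1}\theta_0(x)\theta_0(x+r)F_n(u_0,p)\,dp\le C|k|\,V(u_0)^{1/2}e^{-c_1\ep^2n/2}\|\theta_0\|^2 .
\]
Multiply by $|k|^{-4}$ and sum over $\phi$. Then let $\theta_0$ run through the trigonometric basis normalized in $H^2$, and sum again. This bounds the mean square of the Hilbert-Schmidt norm of $S_{0,n}:H^2\to H^{-2}$. Since $S_{0,n}$ is a contraction on $L^2$, interpolation gives
\[
\E\|S_{0,n}\|_{H^1\to H^{-1}}^4\le\E\|S_{0,n}\|_{H^2\to H^{-2}}^2\le CV(u_0)^{1/2}e^{-c_1\ep^2n/2}.
\]
For $n\le t\le n+1$, the energy estimate in $H^1$ and duality show that $S_{n,t}$ has norm at most $e^{\Gamma_n}$ on $H^{1}$ and on $H^{-1}$. Hence \eqref{eq.mix} holds with
\[
D_\kappa=\sup_{n\ge0}e^{\gamma(n+1)+\Gamma_n}\|S_{0,n}\|_{H^1\to H^{-1}} .
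\]
Bound the square of this supremum by the sum of the squares, and use \eqref{eq.uniform}. We obtain
\begin{equation}\label{eq.D}
\E D_\kappa^2\le CV(u_0)^2\sum_{n\ge0}e^{2\gamma n-c_1\ep^2n/4}\le C\ep^{-2}V(u_0)^2 .
\end{equation}
If $\kappa>\kappa_*$, then $\|\theta(t)\|\le e^{-\kappa_*t}\|\theta_0\|$, and \eqref{eq.mix} holds with $D_\kappa=1$.

{\it Proof of} (2). Take $\kappa=0$ and $\cM=\cM_0$, so that $r(n)=\nabla\Phi_n(x)r$. Let $F=\vartheta(e^{-\gamma n}|r|)$, where $\vartheta\ge0$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Then $\int(F^2+|\nabla F|^2)\,dp\le Ce^{2\gamma n}$. By \eqref{eq.decay},
\[
\int_{|r|\le1}\Prob\big(|\nabla\Phi_n(x)r|\le e^{\gamma n}\big)\,dp\le\int_{|r|\le1}F_n(u_0,p)\,dp\le CV(u_0)^{1/2}e^{\gamma n-c_1\ep^2n/2}.
\]
The right side is summable. By the Borel-Cantelli lemma and Fubini's theorem, almost surely and for almost every $x$, we have $|\nabla\Phi_n(x)|\ge e^{\gamma n}$ for all large $n$. For $n\le t\le n+1$ we have $|\nabla\Phi_t|\ge e^{-\Gamma_n}|\nabla\Phi_n|$. Finally, $\Gamma_n/n\to0$ almost surely by \eqref{eq.uniform}.
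\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.1}]
The preceding proof applies from any integer time $n$, with the same constants. Thus
\[
\|S_{n,t}\|_{H^1\to H^{-1}}\le D^{(n)}e^{-\gamma(t-n)},\qquad t\ge n,
\]
and $\E(D^{(n)})^2$ is bounded uniformly in $n$ and $\kappa$, by \eqref{eq.D} and \eqref{eq.uniform}. Constants may now depend on $\ep$, $u_0$ and $g$.

(1) By the energy identity, $\|\theta(s)\|_1\le\kappa^{-1/2}\|\theta_0\|$ for some $s\in(0,1)$. So $\|\theta(1)\|_1\le e^{\Gamma_0}\kappa^{-1/2}\|\theta_0\|$. Let $t\ge2$. On $[t-1,t]$ we then have
\[
\|\theta\|_{-1}\le m:=D^{(1)}e^{\Gamma_0-\gamma(t-2)}\kappa^{-1/2}\|\theta_0\| .
\]
Since $\|\theta\|^2\le\|\theta\|_{-1}\|\theta\|_1$, it follows that $\frac d{dt}\|\theta\|^2\le-2\kappa m^{-2}\|\theta\|^4$ on this interval. Hence $\|\theta(t)\|\le m\kappa^{-1/2}$. For $t\le2$ we use $\|\theta(t)\|\le\|\theta_0\|$. The claim holds with $D'_\kappa=e^{2\gamma}(1+D^{(1)}e^{\Gamma_0})$.

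(2) By the It\^o isometry,
\[
\E\|P_{\le K}\Theta(t)\|^2=\int_0^t\E\|P_{\le K}S_{s,t}g\|^2\,ds .
\]
The integrand is at most $\|g\|^2$. If $t-s\ge1$ and $n=\lceil s\rceil$, then also
\[
\E\|P_{\le K}S_{s,t}g\|^2\le\|g\|\,K\,\E\big[D^{(n)}e^{\Gamma_{n-1}}\big]e^{-\gamma(t-n)}\|g\|_1\le CKe^{-\gamma(t-s)} .
\]
Integrating the smaller of these two bounds gives the upper estimate.

For the lower estimate, let $t_K=c_2\log K$ with $0<c_2\le1$. Take $c_2$ small and $K$ large. By \eqref{eq.uniform} and Markov's inequality, the event
\[
\int_{t-t_K}^t\|\nabla u\|_{L^\infty}\,ds\le\tfrac12\log K
\]
has probability at least $1/2$. On this event, $\|S_{s,s'}g\|_1^2\le K\|g\|_1^2$ whenever $t-t_K\le s\le s'\le t$. For such $s$, the energy identity and $\kappa\le K^{-2}$ give
\[
\|P_{\le K}S_{s,t}g\|^2\ge\|g\|^2-2\kappa t_KK\|g\|_1^2-K^{-1}\|g\|_1^2\ge\tfrac12\|g\|^2
\]
for $K\ge K_0$. Hence $\E\|P_{\le K}\Theta(t)\|^2\ge\frac14\|g\|^2t_K$.
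\end{proof}

\section{Summary}\label{sec.summary}

Finitely many random forces in an arbitrarily small disc make a two-dimensional Navier-Stokes flow on the torus an exponential mixer, at every Reynolds number and uniformly in the diffusivity. The proof has two steps. Local control synchronizes the flow and a pair of particles up to a fixed tolerance, which gives the gradient estimate \eqref{eq.grad}. Incompressibility and Hardy's inequality then turn that estimate into the contraction \eqref{eq.contract}.

Several questions remain. We have no explicit bound for $N_*$ or $c$ in terms of the Grashof number and the size of $\Omega$. Such a bound would require a quantitative form of Lemma \ref{lem.continue}, in the spirit of the spectral inequality used in \cite{BBJ}. We do not know whether the solenoidal forces \eqref{eq.example} suffice at large amplitude. Finally, the argument does not extend as it stands to no-slip walls, where particles cannot be moved and Proposition \ref{prop.sync} fails.

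\end{document}
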